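\documentclass[a4paper,12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\EE}{\mathcal E}

\begin{document}

\title{Generic global stability of line fields and of\\ lines of curvature on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Boscain, Sacchelli and Sigalotti proved that the line field bisecting a generic pair of vector fields on a surface is locally structurally stable, with only Lemon, Monstar and Star singularities. We show that on a closed surface, orientable or not, the entire phase portrait is stable for a $C^1$-open and dense set of pairs, and we characterize this set. On orientable surfaces it is $C^\infty$-dense. The argument also applies to lines of principal curvature: every immersion of a closed oriented surface in $\R^3$ is a $C^\infty$ limit of immersions with structurally stable principal configuration. This solves a problem of Gutierrez and Sotomayor, who obtained density in the $C^2$ topology.
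\end{abstract}

\section{Introduction}

A line field on a surface $M$ selects a tangent direction, without orientation, at every point outside a singular set. The classical example is a field of principal directions of a surface in $\R^3$, which is singular at the umbilics. To speak of generic line fields in general, Boscain, Sacchelli and Sigalotti \cite{BSS} represent them as bisectors of pairs of vector fields, which they call \emph{proto-line-fields}. Their main theorem says that a $C^1$-generic proto-line-field is stable near each point and that its singularities are Lemons, Monstars and Stars, the three patterns found by Darboux at umbilics.

Stability near each point says nothing about closed leaves, connections between singularities, or recurrence. For vector fields, the global question was answered by Peixoto \cite{Pei}: Morse--Smale fields are stable, and they are $C^k$-dense on closed orientable surfaces. On non-orientable surfaces, $C^1$ density follows from Pugh's closing lemma \cite{Pugh}. Global theories for line fields were developed by Gutierrez \cite{Gut}, by Gu\'i\~nez \cite{Gui}, who proved $C^2$ density of stable positive quadratic differential forms on oriented surfaces, and by Bronshteyn and Nikolaev \cite{BN}, who proved stability and density of Morse--Smale line fields in a class with different singularities. As far as we know, these density theorems concern orientable surfaces.

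The question is harder for lines of curvature, because only the immersion may be perturbed. Gutierrez and Sotomayor described a $C^3$-open class of stable immersions \cite{GS1} and proved that it is $C^2$-dense \cite{GS2}. They asked whether it is $C^3$-dense. This is Problem~1 in \cite{SG}, and it is still reported as open in \cite{Sot}. The obstacle is the removal of recurrent lines of curvature.

In this paper we replace local by global stability in the theorem of \cite{BSS}, on every closed surface (Theorem~\ref{T:main}). We then prove that on oriented surfaces the conclusion holds even within the class of principal line fields, with density in the $C^\infty$ topology (Theorem~\ref{T:curv}). The outline of the density proof is Peixoto's, as presented in \cite{PdM}, and the orientable case of Theorem~\ref{T:main} is the counterpart for proto-line-fields of the results of \cite{Gui,BN}. There are two main new ingredients. The first is that, for a generic immersion, \emph{every} infinitesimal change of the holonomy of a principal foliation is produced by a normal deformation. The second is a $C^1$ perturbation lemma for non-orientable surfaces. It adapts Pugh's selection argument to leaves that return with reversed direction. We do not settle $C^k$ density for $k\ge2$ on non-orientable surfaces.

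Section~\ref{S:def} contains the definitions and the statements. In Section~\ref{S:basic} we describe singularities, limit sets and return maps. Perturbations of the holonomy are constructed in Section~\ref{S:hol}, and they are used in Section~\ref{S:proof} to remove recurrence and prove the theorems. Section~\ref{S:role} discusses the hypotheses and answers a question left open in \cite{BSS}. The appendices contain a transversality computation and the construction of the topological equivalence.

\section{Basic definitions and statement of the main results}\label{S:def}

Throughout, $M$ is a closed connected surface, and manifolds, metrics, fields and immersions are $C^\infty$. For $1\le k\le\infty$, let $\W^k(M)$ be the space of pairs of vector fields with the $C^k$ topology.

\begin{defn}
Let $g$ be a metric on $M$ and $S$ a field of $g$-symmetric traceless endomorphisms of $TM$. The \emph{line field of $(g,S)$} is the eigenline $L$ of the positive eigenvalue of $S$. Its \emph{singularities} are the zeros of $S$, and its \emph{leaves} are its maximal integral curves. A singularity $p$ is \emph{simple} if $\xi\mapsto D_\xi S$ is injective on $T_pM$ and the binary cubic
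\[
c_p(\xi)=\det\bigl(\xi,(D_\xi S)\xi\bigr)
\]
has nonzero discriminant.
\end{defn}

In a local orthonormal frame, tangent vectors are complex numbers and $S\xi=Q\bar\xi$ for a complex function $Q$. The line $L$ makes the angle $\frac12\arg Q$ with the first vector of the frame.

\begin{ex}\label{E:proto}
Fix $g$. The bisector $B(X,Y)$ of a proto-line-field $(X,Y)$ is the line field of
\[
S=g(X,\cdot)Y+g(Y,\cdot)X-g(X,Y)\,\mathrm{id},
\]
for which $Q=XY$.
\end{ex}

\begin{ex}\label{E:curv}
Let $M$ be oriented and let $\alpha:M\to\R^3$ be an immersion, with induced metric $g$ and shape operator $A$. The two principal line fields correspond to $S=\pm(A-\frac12\operatorname{tr}A\,\mathrm{id})$. A $C^3$-small change of $\alpha$ gives a $C^1$-small change of $(g,S)$. At an umbilic, write the cubic part of the Monge form as $\frac a6x^3+\frac b2xy^2+\frac c6y^3$. Injectivity of $DS$ means $b(b-a)\ne0$, and $c_p$ is proportional to $y\,(by^2-cxy+(a-2b)x^2)$. So the simple umbilics are exactly the Darbouxian umbilics of \cite{GS1,SG}.
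\end{ex}

We shall see in Lemma~\ref{L:local} that a simple singularity is a Lemon, a Monstar or a Star, with one, two or three separatrices respectively. A \emph{connection} is a leaf which is a separatrix at both ends. A closed leaf is \emph{hyperbolic} if the derivative of its return map has modulus different from $1$. A non-closed leaf is \emph{recurrent} if each of its halves returns arbitrarily close to each of its points, with the same direction.

\begin{defn}
A line field is \emph{Morse--Smale} if its singularities are simple, its closed leaves are hyperbolic, and it has no connection and no recurrent leaf.
\end{defn}

\begin{defn}
A proto-line-field $(X,Y)$ is \emph{structurally stable in $\W^k(M)$} if, for every $(X',Y')$ in some neighborhood of it, there is a homeomorphism of $M$ taking the singularities and the leaves of $B(X,Y)$ onto those of $B(X',Y')$.
\end{defn}

\begin{thm}[Global genericity theorem]\label{T:main}
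Let $(M,g)$ be a closed Riemannian surface.
\begin{enumerate}
\item The pairs $(X,Y)$ for which $B(X,Y)$ is Morse--Smale form an open and dense subset of $\W^1(M)$. They are exactly the structurally stable elements of $\W^1(M)$.
\item If $M$ is orientable, the same holds in $\W^k(M)$ for every $1\le k\le\infty$.
\end{enumerate}
\end{thm}

The homeomorphism we construct sends each singularity to its continuation, so on closed surfaces this contains the main theorem of \cite{BSS}.

\begin{thm}[Genericity theorem for lines of curvature]\label{T:curv}
Let $M$ be a closed oriented surface. The immersions $M\to\R^3$ whose two principal line fields are Morse--Smale form a $C^3$-open and $C^\infty$-dense set. Consequently, immersions with structurally stable principal configuration are $C^k$-dense for every $k\le\infty$.
\end{thm}

Here stability means that, for each $C^3$-close immersion, a single homeomorphism matches the umbilics and both principal foliations.

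\section{Basic properties of line fields with simple singularities}\label{S:basic}

In this section all singularities are simple.

\subsection{Blow-up and separatrices}

The following description goes back to Darboux; see \cite{GS1,BSS}. We include a proof because we need uniformity under $C^1$-small perturbations.

\begin{lem}\label{L:local}
The separatrices of a simple singularity $p$ divide a neighborhood of it into one hyperbolic sector (Lemon), one hyperbolic and one parabolic sector (Monstar), or three hyperbolic sectors (Star). An arc of leaf contained in the $\varepsilon$-ball around $p$ has length $O(\varepsilon)$. These facts hold uniformly under $C^1$-small changes of $(g,S)$, and compact arcs of separatrices vary continuously.
\end{lem}

\begin{proof}
Use a coordinate $z=re^{i\theta}$ centered at $p$ and an orthonormal frame which agrees with the coordinate frame at $p$. Then $Q=az+b\bar z+O(r^2)$ with $|a|\ne|b|$. The Euclidean angle $\psi(r,\theta)\in\R/\pi\Z$ from the radial direction to $L$ extends smoothly to $r=0$, with
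\begin{equation}\label{E:psi}
2\psi(0,\theta)=\arg\bigl(ae^{-i\theta}+be^{-3i\theta}\bigr),\qquad
c_p(e^{i\theta})=\operatorname{Im}\bigl(ae^{-i\theta}+be^{-3i\theta}\bigr).
\end{equation}
The expression in parentheses changes sign under $\theta\mapsto\theta+\pi$. Thus each real root line of $c_p$ carries exactly one zero of $\psi(0,\cdot)$, and there are one or three zeros $\theta_j$, all simple. Call $\theta_j$ a \emph{saddle} if $\partial_\theta\psi(0,\theta_j)<0$ and a \emph{node} otherwise. The degree of $2\psi(0,\cdot)$ is $-1$ or $-3$. Hence there is one saddle, or two saddles and a node, or three saddles.

The leaves satisfy $r\,d\theta/dr=\tan\psi$. Choose small sectors $\Sigma_j=\{|\theta-\theta_j|\le\eta,\ 0<r\le r_0\}$ on which $\partial_\theta\tan\psi$ is bounded away from $0$ and such that $\tan\psi$ has opposite signs on the two sides. In a saddle sector, solutions separate exponentially in $-\log r$. Exactly one of them stays in the sector down to $r=0$, and this is the separatrix. A leaf entering a saddle sector through a side stays in it, approaching the separatrix, until $r=r_0$. A leaf entering a node sector stays in it and tends to $p$. Between the sectors $|d\log r/d\theta|$ is bounded, so a leaf goes from one sector to the next while $r$ changes by a bounded factor. This gives the description and the length bound.

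A $C^1$-close pair has a unique singularity near $p$, which we translate to the origin. Then $Q/r$ and $\partial_\theta Q/r$, hence $\psi$ and $\partial_\theta\psi$, change uniformly little. So the same sectors work, and the separatrices vary continuously by their uniqueness.
\end{proof}

We orient each separatrix away from its singularity. A half-leaf is \emph{captured} if it enters a node sector or spirals to a hyperbolic closed leaf. This property persists under small changes of the initial point and $C^1$-small changes of $(g,S)$. In particular, a captured separatrix stays captured.

\subsection{Limit sets}

Choose a connection, a direction along it, and one of its sides. If this side leads into a hyperbolic sector, continue along the other separatrix of the sector, and repeat as long as possible. If only hyperbolic sectors and connections are met, the process is periodic and defines a \emph{polycycle}. A polycycle has an increasing return map on a one-sided transversal. It may run along a connection twice, once on each side.

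We use the Poincar\'e--Bendixson theorem for flows with finitely many singular points on a closed surface \cite[Chapter~2]{ABZ}, \cite[Chapter~2]{NZ}. It states that a limit set is a singular point, a closed orbit, a contour made of singular points and orbits joining them, or the closure of a non-closed orbit recurrent in both directions. The oriented lines of $L$ form a double cover of $M$ branched at the singularities. On it, the unit tangent field multiplied by a suitable function flat at the branch points defines such a flow. With Lemma~\ref{L:local} we obtain the following.

\begin{prop}\label{P:PB}
A half of a non-closed leaf tends to a singularity, or spirals to a closed leaf or a polycycle, or has a recurrent leaf in its limit set.
\end{prop}

\subsection{Closed transversals and return maps}

\begin{lem}\label{L:transv}
Every neighborhood of a recurrent leaf contains a two-sided simple closed transversal which meets that leaf.
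\end{lem}

\begin{proof}
Take a short transversal $I$ through the leaf. Among three crossings with the same direction, two are related by a holonomy preserving the orientation of $I$. Tilt the arc between them slightly and close it up along $I$. This gives an immersed closed transversal meeting the leaf. Put it in general position, replace each double point by two disjoint transversal arcs, and keep a component meeting the leaf. If that component is one-sided, take instead the boundary of a thin tubular neighborhood of it.
\end{proof}

Let $C$ be a two-sided closed transversal. Let $\widehat C=C\times\{\uparrow,\downarrow\}$ be the set of its points together with a direction of crossing, and let $\iota$ be the reversal of direction. The first return map $f$ is an injective local diffeomorphism defined on an open subset of $\widehat C$, and $\iota f\iota=f^{-1}$. The involutions $\iota f^n$ have no fixed point, since an arc of leaf cannot be its own reverse.

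Let $\Lambda_j\subset\widehat C$ be the finite set of points whose half-leaf crosses $C$ exactly $j$ more times and then ends at a singularity along a separatrix. Set $\Lambda=\bigcup_{j\ge0}\Lambda_j$.

\begin{lem}\label{L:domain}
The boundary of the domain of $f^n$ is contained in $\Lambda_0\cup\dots\cup\Lambda_{n-1}$.
\end{lem}

\begin{proof}
It suffices to treat $n=1$. Let $x$ be an endpoint of a component $J$ of the domain. Its half-leaf $\ell$ does not return to $C$, so the limit set of $\ell$ is disjoint from $C$. If $\ell$ entered a node sector or spiraled, nearby half-leaves would do the same without returning to $C$, which is false.

Suppose that the limit set contains a recurrent leaf. By Lemma~\ref{L:transv}, $\ell$ crosses infinitely often a closed transversal $C'$ disjoint from $C$. The number of crossings with $C'$ before the return to $C$ is locally constant on $J$, hence constant. But it tends to infinity at $x$, a contradiction.

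Proposition~\ref{P:PB} now gives $x\in\Lambda_0$. So the domain has finitely many components, and its boundary lies in $\Lambda_0$.
\end{proof}

\section{Perturbations of the holonomy}\label{S:hol}

We treat the two examples together. Let $\PP$ be either the set of proto-line-fields on $(M,g)$, or, for $M$ oriented, the set of immersions with a fixed choice of sign in Example~\ref{E:curv}. In both cases we keep only the elements whose singularities are all simple. This is an open and dense condition by Thom's transversality theorem \cite{Hirsch}, since the excluded jets have codimension at least $3$. With the $C^\infty$ topology, $\PP$ is a Baire space. We denote its elements by their line fields.

A \emph{strip} for $L$ is an embedded $T\times[-1,1]$ without singularities, where $T$ is a circle or a compact interval and the vertical segments are arcs of leaves. A small perturbation of $L$ supported in the interior of a strip has a \emph{holonomy} $\tau:T\to T$, from bottom to top.

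\begin{prop}\label{P:flex}
There is a residual set $\FF\subset\PP$ with the following property. Given $L\in\FF$, a strip, and a vector field $v$ on $T$ vanishing near $\partial T$, there is a smooth path $L_\varepsilon$ in $\FF$ with $L_0=L$, equal to $L$ outside a compact subset of the interior of the strip, whose holonomy satisfies $\partial_\varepsilon\tau_\varepsilon|_{\varepsilon=0}=v$.
\end{prop}

\subsection{Proto-line-fields}\label{SS:proto}

Here one can take $\FF=\PP$, and more is true. Let $\tau$ be $C^k$-close to the identity, and equal to it near $\partial T$. Let $\chi(y)$ be $0$ near $-1$ and $1$ near $1$. The curves
\[
y\mapsto\bigl(x+\chi(y)(\tau(x)-x),\,y\bigr)
\]
foliate the strip, and their tangent line makes a $C^k$-small angle $\vartheta$ with $L$. Rotating $Y$ by $2\vartheta$ gives a $C^k$-small perturbation of $(X,Y)$ whose holonomy is exactly $\tau$. It does not change $L$ over the intervals where $\tau$ is the identity.

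\subsection{Lines of principal curvature}

Let $(s,t)$ be principal coordinates near a non-umbilic point, the $s$-curves being the leaves of $L$. Write the metric as $E\,ds^2+G\,dt^2$. Let $\kappa$ be the principal curvature in the direction of $L$, let $\kappa^\perp$ be the other one, and set
\[
d=\kappa-\kappa^\perp,\qquad \beta=\frac{\kappa_s}{d}\sqrt{\frac EG}.
\]
The function $\beta$ is a classical coefficient of Lie sphere geometry \cite{Bla}. The role of $\kappa_s$ in perturbations of lines of curvature goes back to \cite{GS1,GS2}.

\begin{lem}\label{L:var}
Let $w$ be compactly supported in the chart, let $u=\sqrt{EG}\,d\,w$, and let $\mathbf n$ be the unit normal. For the immersions $\alpha+\varepsilon u\mathbf n$, the derivative at $\varepsilon=0$ of the holonomy across the chart is
\begin{equation}\label{E:var}
V(t)=\int(\beta w_t-\beta_tw)\,ds=\frac{d}{dt}\int\beta w\,ds-2\int\beta_tw\,ds .
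\end{equation}
\end{lem}

\begin{proof}
Put $a=E_t/2E$ and $b=G_s/2G$. The Codazzi equations read $\kappa_t=-ad$ and $\kappa^\perp_s=bd$. To first order, the two fundamental forms vary by $-2u\,\mathrm{II}$ and $\operatorname{Hess}u-u\,\mathrm{III}$. Their off-diagonal coefficients therefore vary by $0$ and $u_{st}-au_s-bu_t$. Hence the perturbed leaves satisfy
\[
\frac{dt}{ds}=\varepsilon\,\frac{u_{st}-au_s-bu_t}{Gd}+O(\varepsilon^2).
\]
Set $\rho=1/(Gd^2)$. The Codazzi equations give $\partial_s\log|Gd|=b+\kappa_s/d$ and $\partial_s\log\rho=-2\kappa_s/d$. Integrating the term $u_{st}$ by parts, we get
\[
V=\int\rho\,(\kappa_su_t+\kappa_tu_s)\,ds .
\]
Now write $u=\mu w$ with $\mu=\sqrt{EG}\,d$, and put $\nu=\rho\mu$, so that $\beta=\nu\kappa_s$. After integrating the term $u_s$ by parts, the coefficient of $w_t$ is $\beta$. The coefficient of $w$ is
\[
\nu\kappa_s\,\partial_t\log|\mu|-\mu\,\partial_s(\rho\kappa_t)
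=\nu\kappa_s\bigl(\partial_t\log|\mu|-2a\bigr)-\nu\kappa_{st}.
\]
Since $\nu=E/\mu$, we have $\partial_t\log|\mu|-2a=-\partial_t\log|\nu|$. So this coefficient equals $-\beta_t$.
\end{proof}

Let $\FF$ be the set of immersions in $\PP$ such that, at every non-umbilic point,
\begin{equation}\label{E:rank}
\operatorname{rank}
\begin{pmatrix}
\beta&\partial_s\beta&\partial_s^2\beta&\partial_s^3\beta\\
\beta_t&\partial_s\beta_t&\partial_s^2\beta_t&\partial_s^3\beta_t
\end{pmatrix}=2 .
\end{equation}
A change of principal coordinates multiplies $\beta$ by a nonvanishing function of $s$ and a nonvanishing function of $t$, so the condition is intrinsic. We check in Appendix~\ref{A:jets} that $\FF$ is residual.

\begin{proof}[Proof of Proposition~\ref{P:flex} for immersions]
The first variation of the holonomy is linear in $u$. Using a partition of unity on $T$, we may therefore assume that $v$ is supported in a short interval, over which we choose a principal chart inside the strip. We identify $v$ with a function $v(t)$.

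Fix a nonzero bump function $\chi(s)\ge0$. By \eqref{E:rank}, the functions $\beta(\cdot,t)$ and $\beta_t(\cdot,t)$ are linearly independent on every interval. Their Gram matrix for the measure $\chi\,ds$ is thus invertible for every $t$. Hence there are smooth functions $c_1(t),c_2(t)$, vanishing wherever $v$ does, such that $w=\chi\,(c_1\beta+c_2\beta_t)$ satisfies
\[
\int\beta w\,ds=0,\qquad\int\beta_tw\,ds=-\frac v2 .
\]
By \eqref{E:var}, $V=v$. For small $\varepsilon$, no umbilic appears and \eqref{E:rank} persists on the compact support of $u$. Nothing changes elsewhere, so the path stays in $\FF$.
\end{proof}

\subsection{Closed leaves}

\begin{lem}\label{L:closed}
The set $\HH\subset\PP$ of elements whose closed leaves are all hyperbolic is residual. Moreover, let $L\in\FF$ have a closed leaf $\gamma$.
\begin{enumerate}
\item Arbitrarily small perturbations of $L$ have a hyperbolic closed leaf close and isotopic to $\gamma$.
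\item If a separatrix spirals to $\gamma$, then it is captured for arbitrarily small perturbations of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be the return map of a closed leaf on a short compact transversal $J$. For nearby elements of $\PP$, hyperbolicity of all points of period at most $2$ in $J$ is an open condition. It is also dense. If the leaf is two-sided, $P$ is increasing. For a nearby element of $\FF$, Proposition~\ref{P:flex} gives a family $P_\varepsilon$ with $\partial_\varepsilon P_\varepsilon>0$ on $J$, and we apply Sard's theorem to the projection of the curve $\{P_\varepsilon(x)=x\}$ onto the $\varepsilon$-axis. One-sided leaves occur only for proto-line-fields. There, by Section~\ref{SS:proto}, every small perturbation of $P$ can be realized, and we apply the Kupka--Smale theorem to $P$.

The closed leaves of length at most $n$ and at distance at least $1/n$ from the singularities form a compact set, which depends upper semicontinuously on $L$. Covering it by finitely many transversals as above, we see that their hyperbolicity is an open and dense condition. Thus $\HH$ is residual.

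Let $\gamma$ correspond to $x=0$. If $\gamma$ is one-sided, $P$ is decreasing and its fixed point persists. If it is two-sided, use Proposition~\ref{P:flex} to obtain first $P(\delta)\ne\delta$ for some small $\delta>0$, and then $P(0)\,(P(\delta)-\delta)<0$. Again a fixed point persists. A further perturbation into $\HH$ proves the first assertion.

For the second, we may assume that the separatrix meets $(0,\delta)$ and that $P^2(\delta)<\delta$. If $\gamma$ is one-sided, $P^2$ maps $[P(\delta),\delta]$ into its interior. If it is two-sided, we perturb so that $P(0)>0$, and then $P$ maps $[0,\delta]$ into its interior. In both cases the separatrix is persistently trapped in an interval and spirals to a closed leaf. Again we perturb into $\HH$.
\end{proof}

\section{Elimination of recurrence and proof of the main theorems}\label{S:proof}

In this section, $\PP$ carries the $C^\infty$ topology if $M$ is orientable. If $M$ is not orientable, $\PP$ consists of proto-line-fields and carries the $C^1$ topology. In either case, every nonempty open set meets $\FF\cap\HH$.

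\subsection{Closing or connecting}

\begin{prop}\label{P:close}
Let $L\in\FF$, and let $C\times[-1,1]$ be a strip around a closed transversal $C$ which meets a recurrent leaf. Then arbitrarily small perturbations of $L$ in $\FF$, supported in the strip, have a closed leaf or a connection meeting $C$.
\end{prop}

We record crossings at the exit of the strip. A perturbation with holonomy $\tau$ then has return map $\hat\tau\circ f$, where $\hat\tau$ acts by $\tau$ on $C\times\{\uparrow\}$ and by $\tau^{-1}$ on $C\times\{\downarrow\}$. We shall use the following observation.
\begin{itemize}
\item[$(*)$] Along a path of such perturbations, none of which has a connection meeting $C$, every crossing of a separatrix with $C$ persists and moves continuously.
\end{itemize}
Indeed, the first crossing persists, since nothing changes before it. If the $j$-th crossing persists, it never lies in $\Lambda_0$. By Lemma~\ref{L:domain} it cannot leave the domain of $f$, so the next crossing, if there is one, persists too.

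Let $p\in\widehat C$ be a point of the recurrent leaf. Both $p$ and $\iota p$ are recurrent for $f$, hence for every power of $f$.

\begin{proof}[Proof when $M$ is orientable]
Write $C=\R/\Z$, and orient $C\times\{\uparrow\}$ by $x$ and $C\times\{\downarrow\}$ by $-x$. Together with the direction of crossing, these define the same orientation of $M$. Hence $f$ is increasing, even where it reverses the direction of crossing. Apply Proposition~\ref{P:flex} with $v=1$. For $|\varepsilon|\le\varepsilon_0$, with $\varepsilon_0$ arbitrarily small, we have $\partial_\varepsilon\hat\tau_\varepsilon\ge1/2$ on both components of $\widehat C$. Put $f_\varepsilon=\hat\tau_\varepsilon f$, and assume that no $L_\varepsilon$ has a connection meeting $C$.

Suppose that $p$ and $\iota p$ both belong to $\overline\Lambda$. Then there are $a\in\iota\Lambda$ and $b\in\Lambda$ at distance less than $\varepsilon_0/2$. By $(*)$, they continue as
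\[
a(\varepsilon)=f_\varepsilon^{\,j}\hat\tau_\varepsilon(a_0),\qquad b(\varepsilon)=f_\varepsilon^{-i}(b_0),
\]
with $a_0\in\iota\Lambda_0$ and $b_0\in\Lambda_0$. We have $a'\ge1/2$ and $b'\le0$. So $a(\varepsilon)=b(\varepsilon)$ for some $|\varepsilon|\le\varepsilon_0$. This is a connection, contrary to our assumption.

We may thus assume that $p\notin\overline\Lambda$. Let $J$ be the component of $\widehat C\setminus\overline\Lambda$ containing $p$, and choose $n\ge1$ with $f^n(p)\in J$. By Lemma~\ref{L:domain}, $f^n$ is defined on $J$. The set $f^n(J)$ is open, connected and disjoint from $\Lambda$, so it is contained in $J$. If $J$ were an arc, the $f^n$-orbit of $p$ would be strictly monotone, contradicting recurrence. Hence $J$ is a circle, and all iterates of $f_\varepsilon$ are defined on it. Choose $j\ge1$ with $f^j(p)$ within $\varepsilon_0/2$ of $p$. Since $\partial_\varepsilon f_\varepsilon^{\,j}(p)\ge1/2$, some $f_\varepsilon^{\,j}$ fixes $p$. This gives a closed leaf.
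\end{proof}

\begin{proof}[Proof when $M$ is not orientable]
Suppose first that $f$ is defined on all of $\widehat C$ and exchanges the two components. Then $\iota f$ restricts to an involution without fixed points of each circle, and so preserves orientation. Thus $f^2$ preserves orientation and is conjugate to its inverse by $\iota f$. Its rotation number is $0$ or $1/2$, and $L$ already has a closed leaf meeting $C$. We exclude this case from now on.

\emph{Step 1: a long flow box.} Fix a vector field with compact support in $(0,1)$ whose flow satisfies $\phi_1(1/18)>17/18$, and let $K$ be a bound for its derivative. We transport this flow affinely to any interval $I$. The image of $[1/18,17/18]$ is called the \emph{core} of $I$.

Given $\varepsilon>0$, take $N>K/\varepsilon$. Choose an interval $I_0$ centered at $p$ so small that, for $0\le j<N$, the maps $f^j$ are defined on it, the intervals $f^j(I_0)$ have disjoint projections to $C$, and $\log|(f^j)'|$ oscillates by less than $\varepsilon$. If $\iota f$ maps a whole component of $\widehat C$ onto itself, we also require that it exchange no two points of the same interval $f^j(I_0)$ or $\iota f^j(I_0)$.

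For $I\subset I_0$ and $|t|\le1$, define a diffeomorphism $\tau_t$ of $C$ by
\[
\hat\tau_t=f^j\circ\phi_{t/N}\circ f^{-j}\quad\text{on }f^j(I),\qquad 0\le j<N,
\]
and by $\tau_t=\mathrm{id}$ outside the projections of these intervals. Then $|\log\tau_t'|\le2\varepsilon$. Section~\ref{SS:proto} realizes $\tau_t$ by a path $L_t$ which is $O(\varepsilon)$-close to $L$ in the $C^1$ topology.

The arcs of leaves which cross the strip successively at $x,f(x),\dots,f^{N-1}(x)$, for $x\in I$, fill a flow box $R$. We parametrize its bottom and its top by $I$. We have $L_t=L$ outside $R$, and the holonomy of $L_t$ across $R$ is $\phi_t$.

\emph{Step 2: the choice of $I$.} We identify $I_0$ with its projection to $C$, and write $\lambda J$ for the interval concentric with $J$ and $\lambda$ times as long. Take $J_0$ centered at $p$ with $5J_0\subset I_0$, and a compact arc of the recurrent leaf crossing $J_0$ at least three times. Let $Z$ be the finite set of all crossings of this arc with $I_0$, in either direction.

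If $3J_i$ contains an interval of length $|J_i|/2$ with at least three points of $Z$, call it $J_{i+1}$. All the intervals $3J_i$ lie in $5J_0$, and the process stops at some interval $J$. Each of the two components of $3J\setminus J$ then contains at most four points of $Z$. So it contains a closed interval of length $|J|/6$ disjoint from $Z$. Let $I$ be the convex hull of these two intervals. Then $Z\cap I$ has at least three points, all in the core of $I$.

Thus the leaf makes three consecutive passages through $R$, all in the core. They are joined by two arcs outside $R$. Suppose that one of these arcs joins a point $a$ of the top to a point $b$ of the bottom. Then $\phi_t(b)=a$ for some $|t|\le1$, and $L_t$ has a closed leaf meeting $C$. Otherwise, one arc $\gamma^+$ joins two points $a<b$ of the top, and the other joins two points $a'<b'$ of the bottom.

\emph{Step 3: a separatrix between the endpoints of each arc.} Let $A=f^{N-1}([a,b])$. The arc $\gamma^+$ shows that some involution $\sigma=\iota f^n$ exchanges the endpoints of $A$. We claim that $\sigma$ is not defined on all of $A$.

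If it were, $\sigma(A)$ would be the complementary arc, because $\sigma$ has no fixed point. Then $\sigma$ would be defined on the whole component $D$ of $\widehat C$ containing $A$. So $f(D)$ would be a component, necessarily $\iota D$, since $\sigma(D)=D$. For $n=1$ this contradicts the choice of $I_0$. For $n\ge2$, the map $f$ is also defined on $\iota D$, which is the excluded case. This proves the claim.

By Lemma~\ref{L:domain}, the interior of $A$ meets $\Lambda_j$ for some $j<n$. So a separatrix reaches the top of $R$ at a point $c\in(a,b)$, after $j$ earlier crossings of $C$. Assume that no $L_t$ has a connection meeting $C$. By $(*)$, this point continues as $c(t)$. It never equals $a$ or $b$: the half-leaves of $L_t$ leaving $R$ at these points still follow $\gamma^+$, and so cross $C$ at least $n$ times. Hence $c(t)\in(a,b)$ for all $t$.

In the same way, a separatrix reaches the bottom of $R$ at a point $c'(t)\in(a',b')$. Both points stay in the core, so $\phi_t(c'(t))-c(t)$ is negative at $t=-1$ and positive at $t=1$. Where it vanishes, $L_t$ has a connection meeting $C$, a contradiction.
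\end{proof}

\subsection{Density}

\begin{prop}\label{P:dense}
The Morse--Smale elements are dense in $\PP$.
\end{prop}

\begin{proof}
Call a family of closed leaves \emph{independent} if no two of them bound an annulus without singularities. Let $m(L)$ be the largest size of an independent family of hyperbolic closed leaves. No closed leaf bounds a disc without singularities, so $m$ is bounded in terms of $\chi(M)$ and the number of singularities. Hyperbolic closed leaves persist, so $m$ is lower semicontinuous.

Take a small nonempty open set $\UU\subset\PP$ on which the separatrices can be labelled continuously. Replace it by a small neighborhood of an element maximizing the sum of $m$ and the number of captured separatrices. Then $m$ is constant on $\UU$, and each separatrix is either captured throughout $\UU$ or captured nowhere in $\UU$. In the second case we call it \emph{free}. A separatrix which is a connection for some element of $\UU$ is free. By Lemma~\ref{L:closed}, a free separatrix of an element of $\UU\cap\FF$ does not spiral to a closed leaf.

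In the four steps below, $L\in\UU\cap\FF$, and $\Gamma$ is an independent family of $m$ hyperbolic closed leaves of $L$.

\emph{Step 1: every closed leaf $\gamma\notin\Gamma$ is two-sided and misses every closed transversal disjoint from $\Gamma$.} By Lemma~\ref{L:closed} and the constancy of $m$, the family $\Gamma\cup\{\gamma\}$ is not independent. So $\gamma$ and a member of $\Gamma$ bound an annulus without singularities, and $\gamma$ is two-sided. The line field is transversely orientable on this annulus. A transversal entering the annulus through $\gamma$ can therefore leave it only through the other boundary component.

\emph{Step 2: $L$ has no polycycle.} Suppose that it has one. Take a small strip $R$ across one of its connections $e$, disjoint from $\Gamma$ and meeting the polycycle only in the arc $\{x=0\}$ of $e$. We may assume that the polycycle runs up $e$ on the side $x>0$.

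The leaves which exit the top of $R$ at small $x>0$ follow the polycycle and re-enter $R$ at a point $\pi_1(x)$. The map $\pi_1$ is monotone and $\pi_1(0^+)=0$. They cannot re-enter at the top with $x>0$, for $\pi_1$ would then be an increasing involution, hence the identity. Below, $\delta>0$ is small, and $\tau$ is the holonomy of a small perturbation in $R$ given by Proposition~\ref{P:flex}, with $\tau(x)>x$ on an interval around $0$ containing all the points considered.

If the leaves re-enter at the bottom with $x<0$, the decreasing map $\tau\pi_1$ has a fixed point in $(0,\delta)$. This is a one-sided closed leaf outside $\Gamma$, contradicting Step~1.

If they re-enter at the bottom with $x>0$, the return map of the polycycle is $\pi=\pi_1$. If they re-enter at the top with $x<0$, they exit at the bottom with $x<0$. Their next entry, given by a map $\pi_2$, is on the only remaining half-side, the bottom with $x>0$. In this case $\pi=\pi_2\pi_1$.

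In both cases we may assume that $\pi(\delta)<\delta$. Indeed, if $\pi(\delta)=\delta$, we first break this closed leaf by a perturbation supported away from the polycycle. If $\pi(\delta)>\delta$, we reverse the direction. After the perturbation in $R$, the return map is
\[
\tilde\pi=\tau\pi_1\qquad\text{or}\qquad\tilde\pi=\tau\pi_2\tau^{-1}\pi_1 .
\]
It is defined and increasing on $(0,\delta]$, with $\tilde\pi(0^+)>0$ and $\tilde\pi(\delta)<\delta$. The separatrix which enters the bottom of $R$ along $e$ now exits at $\tau(0)\in(0,\delta)$. It therefore spirals to a closed leaf. This is impossible, because it is free.

\emph{Step 3: if $L$ has the largest number of connections in $\UU\cap\FF$, then it has no recurrent leaf.} Otherwise, Lemma~\ref{L:transv} gives a closed transversal $C$ meeting a recurrent leaf, with a strip around it disjoint from $\Gamma$ and from the connections. The perturbation given by Proposition~\ref{P:close} keeps $\Gamma$ and all these connections. It creates either one more connection or a closed leaf meeting $C$. The first contradicts maximality and the second contradicts Step~1.

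\emph{Step 4: there is no free separatrix.} Take $L$ as in Step~3. By Proposition~\ref{P:PB} and the previous steps, every free separatrix of $L$ is a connection. If there is one, follow it on one side as in the definition of a polycycle. By Step~2 the process stops, at some connection $e$. The chosen side of $e$ leads either into a parabolic sector, or into a hyperbolic sector whose other separatrix is captured. In both cases, the leaves close to $e$ on that side are captured, without returning to a sufficiently small strip across $e$. A perturbation in this strip pushing $e$ to that side makes a free separatrix captured, a contradiction.

Consequently no element of $\UU$ has a connection. Step~3 then applies to every element of $\UU\cap\FF$, and every element of the nonempty set $\UU\cap\FF\cap\HH$ is Morse--Smale.
\end{proof}

\subsection{Proof of Theorems~\ref{T:main} and~\ref{T:curv}}

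The last ingredient is the following proposition, proved in Appendix~\ref{A:stab} by the classical method of canonical regions.

\begin{prop}\label{P:stab}
Let the line field $L$ of $(g,S)$ be Morse--Smale. The line field $L'$ of every $C^1$-close pair is Morse--Smale, and there is a homeomorphism of $M$ taking the leaves of $L$ onto those of $L'$ and each singularity to its continuation.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Propositions~\ref{P:dense} and~\ref{P:stab} give density, openness and stability. Conversely, let $(X,Y)$ be structurally stable in one of the spaces considered. By density, it is equivalent to a Morse--Smale field. So it has no recurrent leaf, and the numbers of singularities, of topological Monstars and of closed leaves are finite and constant near $(X,Y)$.

At a common zero of $X$ and $Y$, moving the zero of $Y$ would increase the number of singularities. Suppose that $X(0)=0$ and $DX(0)e_1=0$ in some chart, and let $\chi$ be a cutoff equal to $1$ near $0$. The field $X-\chi\,x_1X(\varepsilon e_1)/\varepsilon$ tends to $X$ in the $C^\infty$ topology and has the additional zero $\varepsilon e_1$, which is again impossible. The same applies to $Y$. Hence $DS$ is injective at every singularity $p$.

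By \eqref{E:psi}, the map $(a,b)\mapsto c_p$ is an isomorphism onto the space of binary cubics. If $c_p$ had a multiple root, small perturbations near $p$ would produce both a Lemon and three simple roots with the same index, that is, a Monstar. The number of Monstars would not be constant. So all singularities are simple. Their separatrices are topologically distinguished, so there is no connection.

Finally, suppose that a closed leaf is not hyperbolic. It is isolated, hence attracting or repelling on a given side. By Section~\ref{SS:proto} we can keep it closed and make it hyperbolic of the opposite kind. This creates an additional closed leaf, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:curv}]
For each of the two principal line fields, the Morse--Smale condition is $C^3$-open by Proposition~\ref{P:stab} and $C^\infty$-dense by Proposition~\ref{P:dense}. The same is true of the intersection of the two conditions.

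For an immersion in this intersection, the umbilics are Darbouxian, the principal cycles are hyperbolic, and there is no umbilic connection. By Proposition~\ref{P:PB}, every limit set of a principal line is an umbilic or a principal cycle. The stability theorem of Gutierrez and Sotomayor (\cite{GS1}; see \cite[Theorem~2]{SG}) states that these four conditions imply $C^3$ structural stability of the principal configuration.
\end{proof}

\section{The role of the hypotheses}\label{S:role}

\begin{rk}
It is natural to ask whether the second part of Theorem~\ref{T:main} holds on non-orientable surfaces. We have neither proved nor disproved this for $k\ge2$. What is missing is a $C^k$ version of Proposition~\ref{P:close}, since the return map is no longer increasing. The corresponding question for vector fields is Peixoto's conjecture, which to our knowledge is open; see \cite{GP}. As for compactness, global structural stability fails to be dense on open surfaces already for vector fields \cite{PP}.
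\end{rk}

\begin{rk}
In the last section of \cite{BSS}, a metric $g_{X,Y}$ is built from a generic pair $(X,Y)$. Its dual metric is the sum of the squares of $X$, $Y$, $[X,Y]$, $[X,[X,Y]]$ and $[Y,[X,Y]]$. The authors expect the singularities of the bisector for $g_{X,Y}$ to be Darbouxian, generically in $\W^2(M)$. This follows from \eqref{E:psi}.

Indeed, let $X(p)=0\ne Y(p)$. The cubic $c_p$ involves the metric only through its value at $p$, so its discriminant is a rational function of the $2$-jet of $(X,Y)$. If $\det DX(p)<0$, the degree of $2\psi(0,\cdot)$ is $-3$ for every metric, and $c_p$ has three distinct real roots. The discriminant is therefore not identically zero. The jets of non-simple singularities thus lie in an algebraic set of codimension at least $3$, which a generic pair avoids by Thom's theorem.
\end{rk}

\appendix

\section{Genericity of the rank condition}\label{A:jets}

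Near a non-umbilic point, write the surface as a graph $z=h(x,y)$ over its tangent plane, with the $x$-axis along $L$. Normalize the principal coordinates by $E(s,0)=G(0,t)=1$, so that $\partial_s=\partial_x$ and $\partial_t=\partial_y$ at the origin.

The principal curvatures and the unit principal vectors $e_1,e_2$ are smooth functions of the $2$-jet of $h$. At the origin, the differential of $\kappa$ with respect to this jet is $dh_{xx}$. We have $\partial_s=\sqrt E\,e_1$ and $\partial_t=\sqrt G\,e_2$. The Codazzi equations $E_t=-2E\kappa_t/d$ and $G_s=2G\kappa^\perp_s/d$ then show, by induction on $n$, that the derivatives of order $n$ of $E$, $G$, $\kappa$ and $\kappa^\perp$ at the origin are smooth functions of the $(n+2)$-jet of $h$. They also show that
\[
\partial_s^i\partial_t^j\kappa(0)=\partial_x^{i+2}\partial_y^jh(0)+\text{a smooth function of the $(i+j+1)$-jet},\qquad i+j\ge1 .
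\]
It follows that
\[
\partial_s^i\partial_t^j\beta(0)=\frac1d\,\partial_x^{i+3}\partial_y^jh(0)+\text{a smooth function of the $(i+j+2)$-jet}.
\]

The eight entries of the matrix in \eqref{E:rank} have distinct leading terms. So the map sending a non-umbilic $7$-jet of immersion to this matrix, defined locally on the jet space, is a submersion. The $2\times4$ matrices of rank $1$ and of rank $0$ form submanifolds of codimensions $3$ and $8$. Since $\dim M=2$, Thom's transversality theorem shows that the immersions avoiding their preimages form a residual set.

\section{Proof of Proposition~\ref{P:stab}}\label{A:stab}

\emph{Openness.} By Proposition~\ref{P:PB}, each half of a non-closed leaf of $L$ either is captured or ends along a separatrix. There is no connection, so at least one half is captured. In particular, all separatrices are captured.

Every point of $M$ therefore has a neighborhood with the following property. For $L'$ close to $L$, each leaf meeting the neighborhood is the continuation of a given closed leaf of $L$, or has a half captured by this continuation or by a node. At a singularity this follows from the proof of Lemma~\ref{L:local}. By compactness, $L$ has finitely many closed leaves, and $L'$ has no closed leaf other than their continuations, no connection and no recurrent leaf. Thus $L'$ is Morse--Smale.

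\emph{The space of leaves.} After a small diffeomorphism, we may assume that $L$ and $L'$ have the same singularities. Choose disjoint thin tubular neighborhoods $A_i$ of the closed leaves, with boundary transverse to $L$ and $L'$. Set $M_0=M\setminus\bigcup\operatorname{int}A_i$. Let $\EE$ be the union of the circles $\partial A_i$ and of the boundaries of the node sectors, with their vertices removed.

Each captured half of a leaf determines one crossing with $\EE$. Let $Z\subset\EE$ be the finite set of crossings of separatrices. Exchanging the two crossings of a leaf defines a continuous involution $\sigma$ of $\EE\setminus Z$ without fixed points. Define $Z'$ and $\sigma'$ in the same way for $L'$.

The set $Z'$ is close to $Z$, and $\sigma'$ is close to $\sigma$ on compact sets. So the two involutions pair corresponding components, with the same orientations. A component paired with itself is a circle, and any two involutions of a circle without fixed points are conjugate by an orientation-preserving homeomorphism. Hence there is a homeomorphism $H_0$ of $\EE$, preserving each component and its orientation, such that $H_0(Z)=Z'$ and $H_0\sigma=\sigma'H_0$.

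\emph{The homeomorphism on $M_0$.} Map the part of each separatrix lying in $M_0$ to its continuation, proportionally to arc length. Call this map $H$. For $x\in\EE\setminus Z$, let $\ell_x:[0,1]\to M_0$ parametrize the closure of the part of the leaf of $x$ in $M_0$, proportionally to arc length and starting from the end determined by $x$. Define $\ell'_x$ likewise. On the leaves coming from circle components of $\EE\setminus Z$, set $H\circ\ell_x=\ell'_{H_0(x)}$.

From each pair of arc components choose one, parametrize it by $x(u)$ with $u\in(0,1)$, and put
\[
\Phi(u,\lambda)=\ell_{x(u)}(\lambda),\qquad\Phi'(u,\lambda)=\ell'_{H_0(x(u))}(\lambda).
\]
As $u$ tends to $0$ or $1$, the leaf converges either to a separatrix bounding a parabolic sector, or to two separatrices traversed in succession around a hyperbolic sector. By the length bound of Lemma~\ref{L:local}, the parametrizations converge uniformly. So $\Phi$ and $\Phi'$ extend continuously to $[0,1]^2$, and their sides run through corresponding separatrices.

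On these two sides, $H$ is expressed by increasing homeomorphisms $\lambda_0,\lambda_1$ of $[0,1]$. Set
\[
H(\Phi(u,\lambda))=\Phi'\bigl(u,(1-u)\lambda_0(\lambda)+u\lambda_1(\lambda)\bigr).
\]
Finitely many compact pieces of these two kinds cover $M_0$, and the definitions agree on their intersections. Thus $H$ is a continuous bijection of $M_0$, hence a homeomorphism. It maps leaves to leaves, and its restriction to each boundary circle is isotopic to the identity.

\emph{Extension to $A_i$.} Fiber $A_i$ over $\R/\Z$ transversally to both line fields. Let $\varphi_t$ and $\varphi'_t$ be the inward semiflows along the leaves which project to the unit-speed rotation. Since $H|_{\partial A_i}$ is isotopic to the identity, the difference between the projections of $x$ and $H(x)$ lifts to a continuous function $\Delta:\partial A_i\to\R$.

Take a function $\chi$ which increases from $\chi(0)=0$ to the constant value $1$, with $\chi'\max|\Delta|<1$. Set
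\[
H(\varphi_t(x))=\varphi'_{t+\chi(t)\Delta(x)}(H(x)),\qquad x\in\partial A_i,\ t\ge0 .
\]
Near the closed leaf this map preserves the fibers. It therefore extends continuously by sending the closed leaf, fiber by fiber, to its continuation. This completes the construction.\qed

\end{document}
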